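\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath,amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ka}{\Bbbk}
\newcommand{\kka}{\overline{\Bbbk}}
\newcommand{\XX}{\overline{X}}
\newcommand{\WE}{\mathrm{W}(\mathrm{E}_8)}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Br}{\operatorname{Br}}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
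\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{question}[equation]{Question}

\title{Unirationality of del Pezzo surfaces of degree $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an arbitrary del Pezzo surface of degree $1$ over a field $\ka$ of characteristic zero. We construct a geometrically irreducible variety $B$ over $\ka$ such that $X$ is unirational over every field over which $B$ has a point. It follows that all geometrically rational surfaces over pseudo algebraically closed fields of characteristic zero are unirational, and that a geometrically rational surface over a number field is unirational over almost all completions. We also show that every del Pezzo surface of degree $1$ with good reduction over a $p$-adic field is unirational, provided that $p$ exceeds an absolute constant.

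The proof starts from the surfaces $y^2+txy+(a+bt)y=x^3-t^5$, which we parametrize explicitly. They include unirational surfaces over $\Q$ for which the Galois group of the $240$ lines is the whole Weyl group $\WE$. All other surfaces are reached from these by chains of Jacobians of Halphen pencils.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ka$ be a field of characteristic zero. A surface $X$ over $\ka$ is \textit{$\ka$-unirational} if it is dominated by $\Pro^2_{\ka}$ by means of a rational map defined over $\ka$. Such a surface has smooth $\ka$-points, and it is \textit{geometrically rational} by Castelnuovo's criterion. It is an old problem to decide whether these two necessary conditions are sufficient.

By \cite[Theorem 1]{Isk79} a geometrically rational surface is birationally equivalent to a conic bundle or to a del Pezzo surface. For del Pezzo surfaces the following is known.

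\begin{theorem}[{\cite[Chapter IV]{Man74}, \cite{Kol02}, \cite{STV14}, \cite{Gao26}, \cite{KM17}}]
\label{known}
A del Pezzo surface $X$ of degree $d$ over $\ka$ is $\ka$-unirational in each of the following cases:
\begin{enumerate}
\item $d \geqslant 3$ and $X(\ka) \neq \varnothing$;
\item $d = 2$ and $X$ has a $\ka$-point outside the ramification curve of the anticanonical map;
\item $d = 1$ and the Picard number $\rho(X)$ is greater than $1$.
\end{enumerate}
\end{theorem}

For $d=2$ most points of the ramification curve are also allowed, see \cite{Shr26}. Thus in degree at least $2$ one sufficiently general point is enough. Nothing similar was available for $d = 1$ and $\rho(X) = 1$, although these surfaces always have a $\ka$-point. Trepalin \cite[Section 1]{Tr19} proved that they are never birationally equivalent to quotients of $\ka$-rational surfaces by finite groups, and pointed out that none of them was known to be unirational.

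The first unirational examples were found by Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP26}, who also settled the case $\ka = \mathbb{R}$. Their surfaces come from Jacobians of anticanonical pencils on del Pezzo surfaces of higher degree. This restricts the image $\Gamma_X$ of $\Gal(\kka/\ka)$ in the Weyl group $\WE$: either its $8$-dimensional representation is reducible, or it is a group of permutations of nine points (see \cite[Section 3]{CLOP26}). In particular, the typical case $\Gamma_X = \WE$ is not covered.

The main result of this paper has no assumption on $\Gamma_X$ or on the moduli of $X$.

\begin{theorem}
\label{main}
Let $X$ be a del Pezzo surface of degree $1$ over a field $\ka$ of characteristic zero. Then there exists a smooth geometrically irreducible variety $B$ over $\ka$ such that $X_K$ is $K$-unirational for every field $K \supset \ka$ with $B(K) \neq \varnothing$.
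\end{theorem}

For instance, $X$ is unirational over $\ka(B)$. This extension of $\ka$ is regular, so it changes neither $\Gamma_X$ nor $\rho(X)$.

A field is called \textit{pseudo algebraically closed} (or \textit{PAC}) if every geometrically irreducible variety over it has a rational point. Examples are nonprincipal ultraproducts of the fields $\mathbb{F}_p$ and the fixed fields of almost all elements of $\Gal(\overline{\Q}/\Q)$, see \cite{FJ08}. Degree $1$ is the case that was missing from the next theorem; for conic bundles compare \cite{Yan92}.

\begin{theorem}
\label{allsurfaces}
Let $X$ be a geometrically rational surface over a field $\ka$ of characteristic zero.
\begin{enumerate}
\item If $\ka$ is PAC then $X$ is $\ka$-unirational.
\item If $\ka$ is a number field then $X$ is $\ka_v$-unirational for all but finitely many places $v$ of $\ka$.
\end{enumerate}
\end{theorem}

Together with Castelnuovo's criterion this describes the subfields of $\ka(x_1, x_2)$.

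\begin{corollary}
\label{fields}
Let $\ka$ be a PAC field of characteristic zero, and $F$ be a finitely generated extension of $\ka$ of transcendence degree $2$. Then $F$ embeds into $\ka(x_1,x_2)$ over $\ka$ if and only if $F \otimes_{\ka} \kka \cong \kka(x_1,x_2)$.
\end{corollary}

The varieties $B$ of Theorem \ref{main} are twisted forms of the members of a single family. This gives a uniform result over local fields. We say that a del Pezzo surface has \textit{good reduction} if it has a smooth projective model whose special fibre is a del Pezzo surface.

\begin{theorem}
\label{padic}
There is an absolute constant $p_0$ with the following property. If $p > p_0$ and $\ka$ is a finite extension of $\Q_p$, then every del Pezzo surface of degree $1$ over $\ka$ with good reduction is $\ka$-unirational.
\end{theorem}

All these results are deduced from one explicit family. Let $X_{a,b}$ be the sextic surface in $\Pro(1:1:2:3)$ with affine equation
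\begin{equation}
\label{net}
y^2 + txy + (a + bt)y = x^3 - t^5.
\end{equation}

\begin{theorem}
\label{explicit}
Let $\ka$ be a field of characteristic zero, and $a, b \in \ka$. If $X_{a,b}$ is smooth then it is a $\ka$-unirational del Pezzo surface of degree $1$. For the generic surface $X = X_{a,b}$ over $\CC(a,b)$ one has $\Gamma_X = \WE$.
\end{theorem}

\begin{theorem}
\label{overQ}
The surface $X$ over $\Q$ given by
$$
y^2 + txy + 7y = x^3 - t^5
$$
is a $\Q$-unirational del Pezzo surface of degree $1$ with $\Gamma_X = \WE$. The surfaces over $\Q$ with these properties are Zariski dense in the moduli space of del Pezzo surfaces of degree $1$.
\end{theorem}

\begin{remark}
\label{method}
The proof of Theorem \ref{explicit} uses curves of degree $1$ in $\Pro(1:1:2:3)$ for which five of the six points of intersection with the surface are under control. The method of the residual point goes back to Fermat, and was applied in degree $1$ by Ulas \cite{Ul08} and by Salgado and van Luijk \cite{SvL14}, who obtained curves of genus at most $1$ in this way. The new observation is that the lines on the members of the net \eqref{net} form a family parametrized by a rational surface.

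To pass from $X_{a,b}$ to other surfaces we blow up a point of order $2$ on an anticanonical curve and map the resulting Halphen surface to its Jacobian. The use of Jacobians for unirationality is taken from \cite{CLOP26}, where it is attributed to Dolgachev and Gross. The relation between Halphen surfaces and isogenies is well known, see \cite[Chapter V]{CD89}, \cite{DLPU20} and compare \cite{Rai13}. Points of finite order have also been used to prove density of rational points, see the discussion in \cite{DW22}. What we add is that long chains of these maps connect the family \eqref{net} with any given surface, and that such chains form a geometrically irreducible variety. The stabilization argument used for this is in the spirit of \cite{Kol00}.
\end{remark}

The variety $B$ need not have a $\ka$-point. Thus we do not prove unirationality of all del Pezzo surfaces of degree $1$ over an arbitrary field, or over $\Q$. The following question also remains open.

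\begin{question}
Can one omit the conditions on $p$ and on the reduction in Theorem~\ref{padic}?
\end{question}

The paper is organized as follows. Section $2$ contains facts about marked del Pezzo surfaces of degree $1$ and their periods. In Section $3$ we study the net \eqref{net} and prove Theorem \ref{explicit}. In Section $4$ we show that an isogeny of degree $2$ between periods gives a dominant map between surfaces, and prove two propositions about chains of such isogenies. In Section $5$ we construct the examples of Theorem \ref{overQ}. In Section $6$ we prove Theorems \ref{main}, \ref{padic} and \ref{allsurfaces}.

\begin{notation}
The field $\ka$ has characteristic zero, and $\kka$ is an algebraic closure of $\ka$. Irreducible varieties are non-empty by definition. We use the following notation:
\begin{itemize}
\item $\XX = X \otimes \kka$, and $X_K = X \otimes K$ for a field $K \supset \ka$;
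\item $\ell, e_1, \ldots, e_8$ is an orthogonal basis of a lattice with $\ell^2 = 1$ and $e_i^2 = -1$;
\item $\Lambda$ is the orthogonal complement of $3\ell - \sum e_i$; it is a negative definite unimodular lattice of type $\mathrm{E}_8$, and its vectors of square $-2$ are called \textit{roots};
\item $W = \WE$ is the group of isometries of $\Lambda$;
\item $\Lambda_X = K_X^{\perp} \subset \Pic(\XX)$ for a del Pezzo surface $X$ of degree $1$;
\item $\Phi_{15}$ is the cyclotomic polynomial of order $15$; it has degree $8$.
\end{itemize}
\end{notation}

\section{Preliminaries}

For the following facts see \cite[Chapter IV]{Man74}, \cite[Chapter 8]{Dol12} and \cite{Shi90}.

Del Pezzo surfaces of degree $1$ are the smooth sextic surfaces in $\Pro(1:1:2:3)$. On such a surface $X$ the pencil $|-K_X|$ has one base point $o$, and all its members are geometrically integral. We consider a smooth member $E$ as an elliptic curve with origin $o$, and identify it with $\Pic^0(E)$. The points of order $2$ of these curves lie on the curve $C$ of fixed points of the Bertini involution. The curve $C$ is smooth and geometrically irreducible.

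The blowup of $o$ is a geometrically rational elliptic surface with a section and with geometrically integral fibres. Conversely, contracting the zero section of such a surface gives a del Pezzo surface of degree $1$. Restriction to the generic fibre identifies $\Lambda_X$ with the group of sections over $\kka$. The $(-1)$-curves on $\XX$ have classes $-K_X + \alpha$, where $\alpha$ is a root, and do not pass through $o$.

\begin{definition}
A \textit{marking} of a del Pezzo surface $X$ of degree $1$ is an isometry $\nu\colon \Lambda \rightarrow \Lambda_X$.
\end{definition}

A marking is the same thing as a presentation of $\XX$ as a blowup of $\Pro^2_{\kka}$ at points $u_1, \ldots, u_8$ in general position, with exceptional classes $e_1, \ldots, e_8$. There is a unique projective transformation taking $u_1, \ldots, u_4$ to the standard frame. Therefore marked surfaces have no nontrivial automorphisms, and have a fine moduli space
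$$
M \subset (\Pro^2)^4.
$$
It is an open subset defined over $\Q$, and $W$ acts on it by $(X, \nu) \cdot w = (X, \nu w)$.

Let $\gamma\colon \Gal(\kka/\ka) \rightarrow W$ be a continuous homomorphism. For a quasi-projective variety $V$ over $\Q$ with a right action of $W$ we denote by $V_{\gamma}$ the corresponding twisted form over $\ka$. Thus for $K \supset \ka$ one has
$$
V_{\gamma}(K) = \left\{ v \in V(\overline{K}) \mid \sigma(v) = v \cdot \gamma(\sigma) \text{ for all } \sigma \in \Gal(\overline{K}/K) \right\}.
$$

\begin{remark}
\label{descent}
Since marked surfaces have no nontrivial automorphisms, Galois descent identifies $M_{\gamma}(K)$ with the set of isomorphism classes of pairs $(X, \nu)$, where $X$ is a del Pezzo surface of degree $1$ over $K$, and $\nu$ is a marking such that $\sigma \nu = \nu \gamma(\sigma)$ for all $\sigma$. In other words, a surface over $K$ is determined by its geometric point of $M$ together with the action of the Galois group on $\Lambda$.
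\end{remark}

Let $P$ be the variety of triples $(X, \nu, E)$, where $E \in |-K_X|$ is smooth. It is open in a $\Pro^1$-bundle over $M$ and surjects onto $M$.

\begin{definition}
The \textit{period} of $(X, \nu, E)$ is the homomorphism
$$
\chi\colon \Lambda \rightarrow \Pic^0(E) = E, \qquad v \mapsto \nu(v)|_E.
$$
\end{definition}

A nonzero section meets the zero section in finitely many fibres. Hence on any complex surface $X$ the period of a very general curve $E \in |-K_X|$ is injective. The next lemma is classical.

\begin{lemma}
\label{Torelli}
The period identifies $P$ with the moduli space of pairs $(E, \chi)$, where $E$ is an elliptic curve and $\chi\colon \Lambda \rightarrow E$ is a homomorphism that does not vanish on any root.
\end{lemma}

\begin{proof}
The $(-1)$-curve with class $-K_X + \alpha$ meets $E$ at the point $\chi(\alpha)$, so $\chi(\alpha) \neq 0$. Conversely, given $(E, \chi)$, put $u_i = \chi(e_i - e_1)$, and embed $E$ into $\Pro^2$ by the tensor product of $\OO_E(u_1 + u_2 + u_3)$ and the line bundle $\chi(\ell - e_1 - e_2 - e_3)$ of degree $0$. The points $u_i$ are distinct. On their blowup the proper transform of $E$ is an anticanonical curve with self-intersection $1$ and period $\chi$. A $(-2)$-curve would be disjoint from $E$, and $\chi$ would vanish on its class. Thus the blowup is a del Pezzo surface. The two constructions are mutually inverse and can be carried out in families.
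\end{proof}

For a complex elliptic curve $E$ put $A_E = \Hom(\Lambda, E) \cong E^8$. Lemma \ref{Torelli} gives a rational map
$$
\psi_E\colon A_E \dashrightarrow M,
$$
which is regular at every $\chi$ that does not vanish on any root. On a general del Pezzo surface of degree $1$ all singular anticanonical curves are nodal, so the $j$-invariant takes every finite value on the smooth ones. Therefore $\psi_E$ is dominant for every $E$.

By a \textit{cover} of a smooth projective variety we mean a finite \'etale cover of a dense open subset. Its \textit{branch divisor} is the union of the prime divisors over which the corresponding extension of function fields is ramified.

\begin{lemma}
\label{ramified}
Let $M'$ be an irreducible cover of $(\Pro^2_{\CC})^4$ of degree greater than $1$. Then for all but finitely many values of $j(E)$ the cover $\psi_E^* M'$ of $A_E$ has a non-empty branch divisor.
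\end{lemma}

\begin{proof}
The variety $V = (\Pro^2_{\CC})^4$ is simply connected. By purity of the branch locus $M'$ is ramified over a prime divisor $D \subset V$. This divisor has positive degree on one of the factors, say on the one corresponding to $u_8$.

Choose $u_1, \ldots, u_7$ in general position. Their blowup is a double cover of a plane branched in a smooth quartic $Q$. The points $u_8$ for which the configuration $v = (u_1, \ldots, u_8)$ belongs to $D$ form an infinite set. So we can choose $v \in D$ such that $u_8$ differs from $u_1, \ldots, u_7$, and its image $q$ in the plane of $Q$ lies on at most one inflectional tangent of $Q$. The cubics through $u_1, \ldots, u_8$ correspond to the lines through $q$, and thus form a pencil. A general line through $q$ is transversal to $Q$. The projection of $Q$ from $q$ has at least two branch points, so at least two lines through $q$ are tangent to $Q$. One of them is not inflectional. It cuts out on $Q$ a divisor with a double point and without triple points, and the $j$-invariant has a pole there. Hence $j$ is not constant on the pencil.

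Let $\Pi$ be the variety of pairs consisting of a point of $V$, for which the $u_i$ are distinct and the cubics through them form a pencil, and a smooth member of this pencil. The map $\Pi \rightarrow V$ is smooth of relative dimension $1$. By the previous paragraph the map $\Pi \rightarrow V \times \A^1$ given by the $j$-invariant is \'etale at some point over $(v, j_0)$ for all but finitely many $j_0$. Take such a value $j_0 \neq 0, 1728$, and let $j(E) = j_0$. A choice of an isomorphism between $E$ and the Jacobian of the cubic gives an \'etale double cover of the fibre $\Pi_{j_0}$. The construction of Lemma \ref{Torelli} identifies this double cover with an open subset of $A_E$. Thus $\psi_E$, considered as a map to $V$, is regular and \'etale at a point lying over $v \in D$. Near this point $\psi_E^* M'$ is ramified over the preimage of $D$.
\end{proof}

\section{A net of del Pezzo surfaces of degree $1$}

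In this section we prove Theorem \ref{explicit}. The homogeneous equation of $X_{a,b}$ is
$$
y^2 + txy + (aw^3 + btw^2)y = x^3 - t^5w.
$$
The anticanonical curve $w = 0$ is the nodal cubic $y^2 + xy = x^3$, and $X_{a,b}$ is smooth along it because of the term $t^5w$. In particular, for all $a$ and $b$ equation \eqref{net} defines an elliptic curve over $\ka(t)$ with non-constant $j$-invariant.

We start with the pencil $b = 0$. The next two lemmas will also be used in positive characteristic. Put
$$
a_0 = -\frac{3^{12} \cdot 5^{10}}{2^{24}}.
$$

\begin{lemma}
\label{node}
Over a field of characteristic different from $2$, $3$ and $5$ the surface $X_{a,0}$ is smooth for $a \neq 0, a_0$. The surface $X_{a_0,0}$ has exactly one singular point. It is an ordinary double point, and $y \neq 0$ at this point.
\end{lemma}

\begin{proof}
Let $F = y^2 + txy + ay - x^3 + t^5$. The vanishing of $F_x$, $F_t$, $F - yF_y$ and $F_y$ means that
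$$
ty = 3x^2, \qquad xy = -5t^4, \qquad y^2 = t^5 - x^3, \qquad a = -2y - tx.
$$
If one of $t$, $x$, $y$ is zero then all of them are zero, and $a = 0$. Otherwise $3x^3 = -5t^5$, $3y^2 = 8t^5$ and $9x^4 = t^2y^2$. The only solution is
$$
x = -\frac{8}{45}t^2, \qquad y = \frac{64}{675}t^3, \qquad t = \frac{3^5 \cdot 5^4}{2^9}, \qquad a = -\frac{8}{675}t^3 = a_0.
$$
At this point the Hessian determinant of $F$ equals
$$
-240xt^3 + 6x^3 - 20t^5 + 2txy - 2y^2 = -\frac{8}{3}t^5,
$$
which is not zero.
\end{proof}

To see what happens near $a = 0$, put $a = \varepsilon^{15}$ and replace $(t, x, y)$ by $(\varepsilon^6 t, \varepsilon^{10}x, \varepsilon^{15}y)$. The equation of $X_{a,0}$ becomes
\begin{equation}
\label{rescaled}
y^2 + \varepsilon txy + y = x^3 - t^5.
\end{equation}
For $\varepsilon = 0$ this is a smooth del Pezzo surface $X_*$, in any characteristic different from $2$, $3$ and $5$. Multiplication of $\varepsilon$ by a primitive root of unity $\zeta$ of order $15$ induces on $X_*$ the automorphism
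$$
g\colon (t, x, y) \mapsto (\zeta^{-6}t, \zeta^{-10}x, y).
$$

\begin{lemma}
\label{order15}
The characteristic polynomial of $g$ on $\Lambda_{X_*}$ is $\Phi_{15}$.
\end{lemma}

\begin{proof}
The element $g^5$ is an automorphism of order $3$ of the generic anticanonical curve and fixes its origin. Hence $1 + g^5 + g^{10} = 0$ on the group of sections $\Lambda_{X_*}$, and every eigenvalue of $g$ has order $3$ or $15$. Automorphisms act faithfully on $\Lambda_{X_*}$, so some eigenvalue has order $15$. It remains to note that $\Phi_{15}$ is irreducible of degree $8$.
\end{proof}

\begin{lemma}
\label{generation}
If a subgroup $\Gamma \subset W$ contains a reflection and an element $g$ with characteristic polynomial $\Phi_{15}$, then $\Gamma = W$.
\end{lemma}

\begin{proof}
The roots whose reflections belong to $\Gamma$ form a non-empty $g$-invariant root system $R$. Since $g$ acts irreducibly on $\Lambda \otimes \Q$, this system has rank $8$, and $g$ permutes its irreducible components transitively. The number of components divides both $8$ and $15$. Therefore $R$ has type $\mathrm{A}_8$, $\mathrm{D}_8$ or $\mathrm{E}_8$. In the first two cases all automorphisms of $R$ are induced by signed permutation matrices of size at most $9$, and do not have eigenvalues of order $15$.
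\end{proof}

\begin{corollary}
\label{monodromy}
Let $S \subset \A^2_{\Q}$ be the open set of pairs $(a,b)$ for which $X_{a,b}$ is smooth, and let $\widetilde{S} \rightarrow S$ be the $W$-torsor of markings. Then $\widetilde{S}$ is geometrically irreducible. Equivalently, the generic surface $X = X_{a,b}$ over $\CC(a,b)$ has $\Gamma_X = W$.
\end{corollary}

\begin{proof}
Consider the monodromy on the complex line $b = 0$. By Lemma \ref{node} the total space of the pencil is smooth at the node of $X_{a_0,0}$. So a loop around $a_0$ acts as a reflection, by the Picard--Lefschetz formula. By \eqref{rescaled} a loop around $0$ acts as $g^{\pm 1}$. Now apply Lemmas \ref{order15} and \ref{generation}.
\end{proof}

Thus no line of the generic surface $X_{a,b}$ is defined over $\CC(a,b)$. The key fact is that a line can be found over a finite extension which is again a field of rational functions.

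\begin{proposition}
\label{lines}
There exist a $\Q$-rational surface $Y$ and polynomials $\xi$, $\eta$ and $\mu = \mu_0 + \mu_1 t$ in $\Q(Y)[t]$ of degrees at most $2$, $3$ and $1$, such that
\begin{equation}
\label{identity}
\eta^2 + t\xi\eta + \mu\eta = \xi^3 - t^5,
\end{equation}
and the functions $\mu_0$ and $\mu_1$ are algebraically independent.
\end{proposition}

\begin{proof}
All surfaces $X_{a,b}$ contain the curve $(t,x,y) = (z^3, z^5, 0)$. We look for a line through three points $z_1$, $z_2$, $z_3$ of this curve. Put
$$
h = (t - z_1^3)(t - z_2^3)(t - z_3^3), \qquad s = z_1^3 + z_2^3 + z_3^3,
$$
and let $\xi = \xi_2t^2 + \xi_1t + \xi_0$ be the interpolation polynomial with $\xi(z_i^3) = z_i^5$. Its coefficients $\xi_2$, $\xi_1$, $\xi_0$ are homogeneous rational functions of $z_1, z_2, z_3$ of degrees $-1$, $2$, $5$. Hence the functions
$$
\lambda_1 = \xi_1\xi_2^2, \qquad \lambda_2 = s\xi_2^3, \qquad r = \frac{3\lambda_1 + 2\lambda_2 - 1}{\lambda_1 + \lambda_2}
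$$
have degree $0$. At the point $(0,1,2)$ one has $\xi_2 = \frac{3}{7}$, $\xi_1 = \frac{4}{7}$ and $r = \frac{251}{279}$. Thus $\xi_2 \neq 0$, the function $r$ is well defined, and $r \neq 0, 1$.

Consider the dense open cone in $\A^3$ where the $z_i^3$ are distinct, $r$ is regular and $\xi_2 r(1-r) \neq 0$. Let $Y$ be given in this cone by the equation
\begin{equation}
\label{Yequation}
r^2\xi_2 = 1 - r.
\end{equation}
Since $\xi_2$ has degree $-1$ and $r$ has degree $0$, each line of the cone meets $Y$ at exactly one point. Therefore $Y$ is isomorphic to an open subset of $\Pro^2_{\Q}$.

The polynomial $\xi^3 - t^5$ vanishes at the roots of $h$. So $\xi^3 - t^5 = hc$, where
$$
c = \xi_2^3t^3 + (3\lambda_1 + \lambda_2 - 1)t^2 + \ldots
$$
Put
$$
\kappa = r\xi_2^2, \qquad \eta = \kappa h, \qquad \mu = \kappa^{-1}\left(c - \kappa^2h - \kappa t\xi\right).
$$
Then \eqref{identity} holds. On $Y$ one has $\kappa^2 = (1-r)\xi_2^3$ by \eqref{Yequation}. Hence the coefficients of $t^3$ and $t^2$ in $\kappa\mu$ are
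$$
\xi_2^3 - (1-r)\xi_2^3 - r\xi_2^3 = 0, \qquad (3\lambda_1 + \lambda_2 - 1) + (1-r)\lambda_2 - r\lambda_1 = 0.
$$
So $\deg \mu \leqslant 1$.

Consider the fibre of the morphism $(\mu_0, \mu_1)\colon Y \rightarrow \A^2$ over a complex point $(a,b)$. A point of this fibre gives a $\CC(t)$-point $(\xi, \eta)$ of the elliptic curve \eqref{net}, and is determined by the roots of $\eta$ up to finitely many choices. This elliptic curve has non-constant $j$-invariant, so its group of $\CC(t)$-points is finitely generated. Thus the fibre is countable, and therefore finite. It follows that the morphism is dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
The assertion about $\Gamma_X$ is Corollary \ref{monodromy}. Fix $a, b \in \ka$ and put
$$
t_0 = \frac{a - \mu_0}{\mu_1 - b} \in \ka(Y).
$$
Then $\mu(t_0) = a + bt_0$. By \eqref{identity} we obtain a rational map
$$
\left(t_0, \xi(t_0), \eta(t_0)\right)\colon Y_{\ka} \dashrightarrow X_{a,b}.
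$$
Assume that it is not dominant. Since $t_0$ is not constant, the functions $\xi(t_0)$ and $\eta(t_0)$ are then algebraic over $\kka(t_0)$.

Extend the partial derivatives $\partial_0$, $\partial_1$ with respect to $\mu_0$, $\mu_1$ to the field $\kka(Y)$, and apply them to polynomials in $t$ coefficientwise. The derivation $\partial = \partial_1 - t_0\partial_0$ annihilates $t_0$, and hence also $\xi(t_0)$ and $\eta(t_0)$. Therefore
$$
\partial\xi = (t - t_0)u, \qquad \partial\eta = (t - t_0)v
$$
for polynomials $u$ and $v$ of degrees at most $1$ and $2$. Put $F_x = t\eta - 3\xi^2$ and $F_y = 2\eta + t\xi + \mu$. One has $\partial_0\mu = 1$ and $\partial\mu = t - t_0$. Applying $\partial_0$ and $\partial$ to \eqref{identity} we get
$$
F_x\,\partial_0\xi + F_y\,\partial_0\eta + \eta = 0, \qquad F_xu + F_yv + \eta = 0.
$$
The surface $X_{\mu_0,\mu_1}$ is smooth, so the section $(\xi, \eta)$ meets every anticanonical curve at a smooth point. This means that $F_x$ and $F_y$, considered as binary forms of degrees $4$ and $3$, have no common zero. Hence the cubic form $F_y$ divides the quadratic form $u - \partial_0\xi$. We obtain $u = \partial_0\xi$ and $v = \partial_0\eta$, that is,
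$$
\partial_1\xi = t\,\partial_0\xi, \qquad \partial_1\eta = t\,\partial_0\eta.
$$
Then $\partial_1^4\eta = t^4\partial_0^4\eta$ has degree at most $3$ in $t$, so $\partial_0^4\eta = 0$. It follows that all partial derivatives of $\eta$ of order $4$ vanish, and the same holds for $\xi$. Thus the coefficients of $\xi$ and $\eta$ are polynomials in $\mu_0$ and $\mu_1$, and the generic surface of the net has a nonzero section defined over $\kka(\mu_0, \mu_1)$. This contradicts Corollary \ref{monodromy}, because $W$ fixes no nonzero vector of $\Lambda$.
\end{proof}

\section{Chains of isogenies}

In this section we study the correspondence on $M$ obtained by applying an isogeny of degree $2$ to the period.

\begin{definition}
\label{Zdef}
Let $Z$ be the variety of triples $(E, \chi, \tau)$, where $(E, \chi) \in P$, and $\tau \in E$ is a point of order $2$ such that $\chi(\alpha) \neq \tau$ for all roots $\alpha$. Let $\varphi\colon E \rightarrow E/\langle\tau\rangle$ be the quotient map. We denote by
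$$
\pi_1, \pi_2\colon Z \rightarrow M
$$
the morphisms that send $(E, \chi, \tau)$ to the marked surfaces with periods $(E, \chi)$ and $(E/\langle\tau\rangle, \varphi\chi)$ respectively.
\end{definition}

By Lemma \ref{Torelli} these morphisms are well defined. They are defined over $\Q$ and $W$-equivariant.

\begin{lemma}
\label{fibres}
The morphisms $\pi_1$ and $\pi_2$ are smooth and surjective, and all their geometric fibres are irreducible curves.
\end{lemma}

\begin{proof}
Each of them is the composition of an \'etale morphism $Z \rightarrow P$ and the projection $P \rightarrow M$. Let $X$ be a complex marked surface, and let $C^{\circ} \subset C$ be the set of points of order $2$ on smooth anticanonical curves. The fibre of $\pi_1$ over $X$ is obtained from $C^{\circ}$ by removing the finitely many points lying on $(-1)$-curves.

A point of the fibre of $\pi_2$ consists of a smooth curve $E \in |-K_X|$, an isogeny $\varphi\colon E' \rightarrow E$ of degree $2$, and a lift of the period $\chi$ of $E$ to $E'$. The pair $(E, \varphi)$ is determined by the point of $C^{\circ}$ that generates the kernel of the dual isogeny. So the fibre is a torsor over $C^{\circ}$ under $\Hom(\Lambda, \Z/2\Z)$. It is connected if for every $v \in \Lambda \setminus 2\Lambda$ the double cover of $C^{\circ}$ parametrizing the lifts of $\chi(v)$ is nontrivial.

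Write the generic anticanonical curve $\mathcal{E}$ over $\CC(t)$ as $y^2 = f(x)$. Then $\CC(C) = \CC(t)(\theta)$, where $\theta$ is a root of the irreducible cubic $f$. The double cover in question is given by the square root of $x(v) - \theta$, where $v$ is considered as a point of $\mathcal{E}(\CC(t)) \cong \Lambda$. It is nontrivial, because the $2$-descent homomorphism
$$
x - \theta\colon \mathcal{E}(\CC(t))/2\mathcal{E}(\CC(t)) \rightarrow \CC(C)^*/\CC(C)^{*2}
$$
is injective (see \cite[\S\S 14, 15]{Cas91}).
\end{proof}

\begin{proposition}
\label{domination}
Let $\gamma\colon \Gal(\kka/\ka) \rightarrow W$ be a continuous homomorphism, and $z \in Z_{\gamma}(\ka)$. Let $X_1$ and $X_2$ be the surfaces over $\ka$ corresponding to the points $\pi_1(z)$ and $\pi_2(z)$ of $M_{\gamma}(\ka)$. Then there is a dominant rational map $X_1 \dashrightarrow X_2$ of degree $4$ defined over $\ka$.
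\end{proposition}

\begin{proof}
The point $z$ gives a smooth curve $E \in |-K_{X_1}|$ defined over $\ka$ and a point $\tau \in E(\ka)$ of order $2$. Let $H \rightarrow X_1$ be the blowup of $\tau$, and $R$ be the exceptional curve. We keep the notation $E$ for the proper transform. Then $E \sim -K_H$, and $N = \OO_E(E) = \OO_E(o - \tau)$ has order $2$. The exact sequences
$$
0 \rightarrow \OO_H((n-1)E) \rightarrow \OO_H(nE) \rightarrow N^{\otimes n} \rightarrow 0, \qquad n = 1, 2,
$$
show that $h^0(E) = 1$, $h^1(E) = 0$, and that $|2E|$ is a pencil without base points. It defines a relatively minimal fibration $f\colon H \rightarrow \Pro^1_{\ka}$ into curves of genus $1$. Let $2E$ be the fibre over $0$.

The other geometric fibres of $f$ are integral. Indeed, a component of a reducible fibre is a $(-2)$-curve disjoint from $E$. Since $K_H^{\perp} = \Lambda_{X_1} \oplus \Z K_H$, its class is $\alpha + nK_H$ for a root $\alpha$. Restricting to $E$ we get $\chi(\alpha) \in \{0, \tau\}$, which is excluded. Since $R$ is a bisection, a second multiple fibre would be twice a curve of $|E|$, and this contradicts $h^0(E) = 1$.

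Let $J \rightarrow \Pro^1_{\ka}$ be the Jacobian fibration of $f$. Its geometric fibres have the same Kodaira types as the reduced fibres of $f$ (see \cite[Chapter V]{CD89}). So they are integral, the fibre $J_0$ is smooth, and $J$ has Euler number $12$. Hence $J$ is geometrically rational, and the contraction of its zero section is a del Pezzo surface $X'$ of degree $1$ over $\ka$. The map $q \mapsto [2q - R]$ of the generic fibres gives a dominant map $X_1 \dashrightarrow X'$ of degree $4$. Restriction to the generic fibre of $f$ gives a Galois equivariant homomorphism $\iota$ from $\Lambda_{X_1}$ to the group of sections $\Lambda_{X'}$. By Remark \ref{descent} it remains to show that $\iota$ is an isometry, and that for the resulting marking of $X'$ the period of $J_0$ is $(E/\langle\tau\rangle, \varphi\chi)$. For this we may assume that $\ka = \kka$.

After the base change $R \rightarrow \Pro^1$ the fibration $f$ has a section, and its generic fibre becomes isomorphic to its Jacobian. Let $T \rightarrow R$ be a smooth projective model of this curve with morphisms of degree $2$ to $H$ and to $J$. For $v \in \Lambda_{X_1}$ let $D_1$ and $D_2$ be the pullbacks of $v$ and $\iota(v)$ to $T$. They agree on the generic fibre, so $D_1 - D_2$ is a combination of vertical curves. Each $D_i$ is orthogonal to all vertical curves, because the fibres of $H$ and $J$ are irreducible. Therefore
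$$
2v^2 - 2\iota(v)^2 = (D_1 + D_2) \cdot (D_1 - D_2) = 0.
$$
Thus $\iota$ preserves the intersection form. It is bijective, since both lattices are unimodular of rank $8$.

The map $R \rightarrow \Pro^1$ is ramified over $0$, since $R \cdot E = 1$. Over a neighbourhood of $E$ the normalization of $H \times_{\Pro^1} R$ is an \'etale double cover of $H$, and is smooth over $R$. Its fibre over the ramification point is the double cover $\widetilde{E} \rightarrow E$ defined by $N$. Hence $J_0 \cong \Pic^0(\widetilde{E})$, and the value of the section $\iota(v)$ at $0$ is the pullback of $\chi(v)$ to $\widetilde{E}$. The pullback $\Pic^0(E) \rightarrow \Pic^0(\widetilde{E})$ is an isogeny whose kernel is generated by $N$, that is, by $\tau$. This gives the required period.
\end{proof}

In the rest of this section we work over $\CC$. For an irreducible variety $V$ with a morphism to $M$ put
$$
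V^{\downarrow} = V \times_{M, \pi_1} Z, \qquad V^{\uparrow} = V \times_{M, \pi_2} Z.
$$
We map these varieties to $M$ by $\pi_2$ and by $\pi_1$ respectively. They are irreducible by Lemma \ref{fibres}. Iterating $n$ times we get irreducible varieties $V^{\downarrow n}$ and $V^{\uparrow n}$ over $M$. They parametrize the chains of $n$ maps from Proposition \ref{domination} that begin, respectively end, in $V$.

At each step of a chain one may choose a new anticanonical curve. One may also keep the curve produced by the previous step. Multiplication by $2^r$ is a composition of $2r$ isogenies of degree $2$. So if $2^r\chi$ does not vanish on any root, then there is a chain of length $2r$ from $\psi_E(\chi)$ to $\psi_E(2^r\chi)$.

\begin{lemma}
\label{limit}
Every point $m \in M$ lies in the closure of $\pi_1(\pi_2^{-1}(m))$.
\end{lemma}

\begin{proof}
Write the corresponding surface as $y^2 = 4x^3 - g_2(t)x - g_3(t)$, so that the anticanonical curve $E_0$ given by $t = 0$ is singular. Choose a sequence $t_n \rightarrow 0$ for which the curves $E_{t_n}$ are smooth. Let $L_n \subset \CC$ be the lattice with invariants $g_2(t_n)$, $g_3(t_n)$, and let $\omega_n$, $\omega'_n$ be its reduced basis, with $|\omega_n| \leqslant |\omega'_n|$. The invariants are bounded and the discriminant tends to zero. So $\omega_n$ is bounded away from $0$, and $\omega'_n \rightarrow \infty$. After passing to a subsequence the lattices $L_n$ converge to a discrete subgroup $L_{\infty}$ of rank at most $1$. The sublattices
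$$
L'_n = \Z\omega_n + 2\Z\omega'_n
$$
of index $2$ have the same limit.

For a discrete subgroup $L \subset \CC$ consider the map $w_L = (\wp_L : \wp'_L : 1)$ from $\CC$ to $\Pro^2$. Both $w_{L_n}$ and $w_{L'_n}$ converge locally uniformly to $w_{L_{\infty}}$, and the latter map identifies $\CC/L_{\infty}$ with the group of smooth points of $E_0$. All sections meet $E_0$ at smooth points. Therefore the periods of $E_{t_n}$ have lifts $\widetilde{\chi}_n\colon \Lambda \rightarrow \CC$ that converge to a homomorphism $\widetilde{\chi}_{\infty}$. It maps no root to $L_{\infty}$, since no $(-1)$-curve passes through $o$.

Extend $\widetilde{\chi}_n$ to $\Lambda \otimes \Q$. For $L = L_n$ or $L = L'_n$ consider the eight points
$$
w_L\left(\widetilde{\chi}_n\left(e_i - \tfrac{1}{3}\ell\right)\right), \qquad i = 1, \ldots, 8.
$$
On their blowup the cubic $\CC/L$ has period $\widetilde{\chi}_n \bmod L$. So for $L = L_n$ these points represent $m$, and for $L = L'_n$ they represent a point $m_n \in \pi_1(\pi_2^{-1}(m))$. The two sequences of configurations have the same limit. It consists of distinct points, no three of which are collinear, because $\widetilde{\chi}_{\infty}$ maps no root to $L_{\infty}$. Near such a configuration the normalization of the first four points is continuous. Hence $m_n \rightarrow m$.
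\end{proof}

\begin{proposition}
\label{up}
For every point $m \in M$ the morphism $\{m\}^{\uparrow 8} \rightarrow M$ is dominant.
\end{proposition}

\begin{proof}
Let $\Omega_n$ be the closure of the image of $\{m\}^{\uparrow n}$. It is irreducible, and $\Omega_{n+1}$ is the closure of $\pi_1(\pi_2^{-1}(\Omega_n))$. By Lemma \ref{limit} one has $\Omega_n \subset \Omega_{n+1}$. Assume that $\Omega_8 \neq M$. Since $\dim M = 8$, there is $n \leqslant 7$ such that $\Omega_n = \Omega_{n+1}$. Then every chain that ends in $\Omega_n$ begins in $\Omega_n$.

Choose $(E, \chi) \in P$ over $m$. We see that $\psi_E(\chi') \in \Omega_n$ whenever $2^r\chi' = \chi$ for some $r$. These points $\chi'$ are dense in $A_E$, and $\psi_E$ is dominant. Thus $\Omega_n = M$, a contradiction.
\end{proof}

In the opposite direction we need more than dominance.

\begin{proposition}
\label{down}
Let $V$ be an irreducible variety with a morphism to $M$. Then for large $n$ the morphism $V^{\downarrow n} \rightarrow M$ is dominant, and its generic fibre is geometrically irreducible.
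\end{proposition}

\begin{proof}
Let $\Omega_n$ be the closure of the image of $V^{\downarrow n}$. Then
\begin{equation}
\label{inclusion}
\pi_1^{-1}(\Omega_n) \subset \pi_2^{-1}(\Omega_{n+1}).
\end{equation}
By Lemma \ref{fibres} these are irreducible closed sets of dimensions $\dim\Omega_n + 1$ and $\dim\Omega_{n+1} + 1$. So $\dim\Omega_n$ does not decrease, and there is $n_0$ such that \eqref{inclusion} is an equality for all $n \geqslant n_0$. In particular, a chain of length $2r$ begins in $\Omega_{n_0}$ if and only if it ends in $\Omega_{n_0+2r}$.

Choose $(E, \chi) \in P$ over a point of $\Omega_{n_0}$ such that $\chi$ is injective. Let $\delta \in A_E$ be a point with $2^r\delta = 0$. There are chains of length $2r$ from both $\psi_E(\chi)$ and $\psi_E(\chi + \delta)$ to $\psi_E(2^r\chi)$. Hence $\psi_E(\chi + \delta) \in \Omega_{n_0}$. As $r$ varies, the points $\chi + \delta$ form a dense subset of $A_E$. Therefore $\Omega_{n_0} = M$.

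Now put $F = \CC(M)$. For $n \geqslant n_0$ let $F_n$ be the algebraic closure of $F$ in $\CC(V^{\downarrow n})$, and $d_n = [F_n : F]$. We have to show that $d_n = 1$ for large $n$. By Lemma \ref{fibres} the field $\CC(Z)$ is a regular extension of $F$ for both embeddings. So
$$
\pi_i^*F_n = F_n \otimes_{F, \pi_i} \CC(Z)
$$
is a field of degree $d_n$ over $\CC(Z)$. The field $\CC(V^{\downarrow n})$ is regular over $F_n$, hence $\CC(V^{\downarrow(n+1)})$ is regular over $\pi_1^*F_n$. Thus $\pi_1^*F_n$ is the algebraic closure of $\CC(Z)$ in $\CC(V^{\downarrow(n+1)})$, and it contains $\pi_2^*F_{n+1}$. It follows that $d_{n+1} \leqslant d_n$. So there is $n_1$ such that for all $n \geqslant n_1$ one has $d_n = d_{n_1}$ and
$$
\pi_1^*F_n \cong \pi_2^*F_{n+1}.
$$

Let $M_n$ be the cover of $(\Pro^2)^4$ with function field $F_n$. For $n \geqslant n_1$ the covers $\pi_1^*M_n$ and $\pi_2^*M_{n+1}$ are defined and isomorphic over a dense open set $Z_n \subset Z$. The triples $(E, \chi, \tau)$ with fixed $(E, \tau)$ form an irreducible divisor in $Z$, and only finitely many such divisors are disjoint from a given $Z_n$. Choose $E$ with very general $j$-invariant, and factor multiplication by $2$ as $E \rightarrow E' \rightarrow E$. Then the divisors corresponding to these two isogenies meet all the sets $Z_n$. Composing two isomorphisms we obtain isomorphisms of covers of $A_E$:
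$$
\psi_E^*M_n \cong [2]^*\psi_E^*M_{n+2}, \qquad n \geqslant n_1.
$$
Let $\Delta_n \subset A_E$ be the branch divisor of $\psi_E^*M_n$. Since $[2]$ is \'etale, one has
$$
\Delta_{n_1} = [2^r]^{-1}(\Delta_{n_1+2r})
$$
for all $r$. So $\Delta_{n_1}$ is invariant under translations by a dense subgroup of $A_E$, and therefore is empty. By Lemma \ref{ramified} we get $d_{n_1} = 1$.
\end{proof}

\section{Examples}

In this section we prove Theorem \ref{overQ}. Its first assertion is checked in the following example.

\begin{example}
\label{seven}
Let $X = X_{7,0}$ over $\Q$. This surface is smooth by Lemma \ref{node} and $\Q$-unirational by Theorem \ref{explicit}. We find two elements of $\Gamma_X$ in inertia groups.

Adjoin $\varepsilon = \sqrt[15]{7}$ to the maximal unramified extension of $\Q_7$. Then \eqref{rescaled} is a smooth model of $X$ with special fibre $X_*$. The inertia group at $7$ acts on $\Lambda_X \cong \Lambda_{X_*}$ through the group $\langle g \rangle$, and surjects onto it. By Lemma \ref{order15} the group $\Gamma_X$ contains an element with characteristic polynomial $\Phi_{15}$.

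Next, one has
$$
2^{24}(7 - a_0) = 7 \cdot 2^{24} + 3^{12} \cdot 5^{10} \equiv 66 \pmod{121}.
$$
Thus $7 - a_0$ has $11$-adic valuation $1$. By Lemma \ref{node} the reduction of $X$ modulo $11$ has one singular point, which is an ordinary double point, and the model over $\Z_{11}$ is regular. By the Picard--Lefschetz formula \cite[Expos\'e XV]{SGA7} the image of the inertia group at $11$ is generated by a reflection. Hence $\Gamma_X = W$ by Lemma \ref{generation}.

In particular, $\rho(X) = 1$. By the result of \cite{Tr19} quoted in the introduction, $\Q(X)$ is a subfield of $\Q(x_1, x_2)$ that is not isomorphic to the field of invariants of any finite group acting on $\Q(x_1, x_2)$.
\end{example}

\begin{proposition}
\label{dense}
Consider all $\Q$-unirational del Pezzo surfaces $X$ of degree $1$ over $\Q$ with $\Gamma_X = W$, with all their markings. The corresponding points are Zariski dense in $M$.
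\end{proposition}

\begin{proof}
Let $\Omega \subset M$ be the closure of this set. The variety $\widetilde{T} = \widetilde{S}^{\downarrow}$ is defined over $\Q$, and it is geometrically irreducible by Corollary \ref{monodromy}. It is a $W$-torsor over an open subset $T$ of the variety of triples $(a, b, \tau)$, where $\tau$ lies on the curve $C \subset X_{a,b}$. The latter condition on $\tau = (t,x,y)$ is
$$
a = -2y - tx - bt, \qquad y^2 + x^3 = t^5.
$$
The surface $y^2 + x^3 = t^5$ is a weighted cone over $\Pro^1_{\Q}$, so it is $\Q$-rational. Hence $T$ is $\Q$-rational.

For $r \geqslant 1$ let $\widetilde{T}_r \subset \widetilde{T}$ be the dense open set where $2^r\chi$ does not vanish on any root. Applying alternately the isogeny $E \rightarrow E/\langle\tau\rangle$ and its dual, we attach to each point of $\widetilde{T}_r$ a chain of length $2r$ that ends at $\psi_E(2^r\chi)$. This construction is $W$-equivariant and defined over $\Q$. By Hilbert's irreducibility theorem the $\Q$-points of $\widetilde{T}_r/W$ for which $\Gamma_{X_{a,b}} = W$ are dense. For each of them the chain consists of $\Q$-points of $Z_{\gamma}$ for a surjective $\gamma$. Its last surface has Galois group $W$, and is $\Q$-unirational by Theorem \ref{explicit} and Proposition \ref{domination}. Therefore $\psi_E(2^r\chi) \in \Omega$ for all complex points of $\widetilde{T}_r$.

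The $j$-invariant is not constant on the anticanonical pencil of $X_{a,b}$. So there is a complex point of $\widetilde{T}$ such that $\chi$ is injective and $E$ has no complex multiplication. Then $\Hom(A_E, E) = \Lambda$, and $\chi$ generates a Zariski dense subgroup of $A_E$. In a connected commutative algebraic group in characteristic zero every infinite subset of a dense cyclic subgroup is dense, see \cite[Theorem 7]{CS93}. Thus the points $2^r\chi$ are dense in $A_E$, and $\Omega = M$.
\end{proof}

\section{Proofs of the main results}

We first join the two kinds of chains from Section $4$.

\begin{proposition}
\label{universal}
There exist a quasi-projective variety $\BB$ over $\Q$ with an action of $W$ and a smooth surjective $W$-equivariant morphism $\BB \rightarrow M$ with geometrically irreducible fibres that has the following property. For any field $\ka$ of characteristic zero and any continuous homomorphism $\gamma\colon \Gal(\kka/\ka) \rightarrow W$, every surface in the image of $\BB_{\gamma}(\ka) \rightarrow M_{\gamma}(\ka)$ is $\ka$-unirational.
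\end{proposition}

\begin{proof}
The variety $\widetilde{S}$ of Corollary \ref{monodromy} is geometrically irreducible and has a $W$-equivariant morphism to $M$. By Proposition \ref{down} there is $n$ such that $G = \widetilde{S}^{\downarrow n}$ has a geometrically irreducible generic fibre over $M$. Choose a dense $W$-invariant open set $U \subset M$ defined over $\Q$, over which $G \rightarrow M$ is smooth and surjective with geometrically irreducible fibres.

Let $Z^{(8)}$ be the variety of all chains of length $8$, and let $h_1, h_2\colon Z^{(8)} \rightarrow M$ send a chain to its beginning and to its end. By Lemma \ref{fibres} the morphism $h_2$ is smooth, and its fibre $\{m\}^{\uparrow 8}$ over a geometric point $m$ is irreducible. By Proposition \ref{up} the open set $h_1^{-1}(U)$ meets every fibre of $h_2$. Put
$$
\BB = G|_U \times_U h_1^{-1}(U),
$$
and map it to $M$ by $h_2$. This morphism is a composition of two smooth surjective morphisms with geometrically irreducible fibres, so it has the same properties.

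A $\ka$-point of $\BB_{\gamma}$ gives a $\ka$-point of $\widetilde{S}_{\gamma}$, that is, a smooth surface $X_{a,b}$ with $a, b \in \ka$ together with a marking for which the Galois action is $\gamma$. It also gives $n + 8$ points of $Z_{\gamma}(\ka)$ that form a chain from this surface to the image $X$ of the given point in $M_{\gamma}(\ka)$. By Proposition \ref{domination} there is a dominant map $X_{a,b} \dashrightarrow X$ over $\ka$. So $X$ is $\ka$-unirational by Theorem \ref{explicit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a marking of $X$. By Remark \ref{descent} it defines a homomorphism $\gamma$ and a point $m \in M_{\gamma}(\ka)$. Let $B$ be the fibre of $\BB_{\gamma} \rightarrow M_{\gamma}$ over $m$. It is smooth and geometrically irreducible. If $B(K) \neq \varnothing$ then $X_K$ is $K$-unirational by Proposition \ref{universal} applied to the field $K$.
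\end{proof}

\begin{proof}[Proof of Theorem \ref{padic}]
The conditions of general position define $M$ as an open subscheme of $(\Pro^2_{\Z})^4$. For a suitable even integer $N$ the morphism $\BB \rightarrow M$ extends to a smooth surjective $W$-equivariant morphism of quasi-projective schemes over $\Z[1/N]$ with geometrically irreducible fibres. Let $d$ be their dimension. By constructibility of direct images there is a constant $c$ that bounds the sum of the $2$-adic Betti numbers with compact support of every geometric fibre. Put $p_0 = \max(N, c^2)$.

Let $\ka$ be a finite extension of $\Q_p$ with $p > p_0$, let $\OO$ be its ring of integers and $\mathbb{F}_q$ be its residue field. Assume that $X$ has good reduction. After an unramified extension the $(-1)$-curves of the special fibre lift to the model, and the model becomes a blowup of the plane at eight sections that are in general position in both fibres. Therefore $\gamma$ is unramified, the twisted forms $\BB_{\gamma}$ and $M_{\gamma}$ are defined over $\OO$, and $m \in M_{\gamma}(\OO)$. So $B$ has a smooth model over $\OO$, whose special fibre $B_0$ is geometrically isomorphic to a fibre of $\BB \rightarrow M$. By the trace formula and \cite[Th\'eor\`eme 3.3.1]{Del80} one has
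$$
|B_0(\mathbb{F}_q)| \geqslant q^d - cq^{d - \frac{1}{2}} > 0.
$$
By Hensel's lemma $B(\ka) \neq \varnothing$, and $X$ is $\ka$-unirational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allsurfaces}]
We claim that $X$ becomes unirational over a finitely generated regular extension of $\ka$. By \cite[Theorem 1]{Isk79} we may assume that $X$ is a del Pezzo surface or a conic bundle. For degree $1$ the claim follows from Theorem \ref{main}. For degree at least $2$ we apply Theorem \ref{known} over $\ka(X)$ to the generic point of $X$.

For a conic bundle we recall the standard argument (compare \cite{Yan92}). After a regular extension the base is $\Pro^1_{\ka}$, and we choose a coordinate $t$ such that the fibre at infinity is smooth. Let the discriminant be the spectrum of the \'etale algebra $\ka[\theta]$, where $\theta$ is the image of $t$. The residues of the class $\beta \in \Br(\ka(t))$ of the generic fibre are given by an invertible element $\delta \in \ka[\theta]$. Consider the variety $B'$ of solutions of the equation
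$$
c_1(\theta - c_2) = \delta z^2,
$$
where $c_1 \neq 0$ and $c_2$ are scalars and $z$ is an invertible element of the algebra. Over $\kka$ it is obtained by extracting square roots of the functions $c_1(\theta_i - c_2)$, where $\theta_i$ are the points of the discriminant. These functions are independent modulo squares, so $B'$ is geometrically irreducible. Over $K = \ka(B')$ the base change $t = c_2 + u^2/c_1$ kills all residues of $\beta$. Hence the pullback of $\beta$ comes from $\Br(K)$, and vanishes after we replace $K$ by the function field of a Severi--Brauer variety. Then the pullback of the conic bundle has a section, so it is a rational surface that dominates $X$. This proves the claim.

Spreading out a parametrization, we find a smooth geometrically irreducible variety $B$ over $\ka$ such that $X_K$ is $K$-unirational whenever $B(K) \neq \varnothing$. If $\ka$ is PAC then $B(\ka) \neq \varnothing$. If $\ka$ is a number field then $B(\ka_v) \neq \varnothing$ for almost all $v$, by the Lang--Weil estimate and Hensel's lemma.
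\end{proof}

\begin{thebibliography}{CLOP26}

\bibitem[Cas91]{Cas91}
J.\,W.\,S.\,Cassels, \emph{Lectures on elliptic curves}, London Math. Soc. Student Texts 24, Cambridge Univ. Press, 1991.

\bibitem[CLOP26]{CLOP26}
I.\,Cheltsov, K.\,Loginov, D.\,Orlov, Yu.\,Prokhorov, \emph{Unirational del Pezzo surfaces of degree one}, arXiv:2608.15435.

\bibitem[CD89]{CD89}
F.\,Cossec, I.\,Dolgachev, \emph{Enriques surfaces I}, Progr. Math. 76, Birkh\"auser, 1989.

\bibitem[CS93]{CS93}
S.\,D.\,Cutkosky, V.\,Srinivas, \emph{On a problem of Zariski on dimensions of linear systems}, Ann. of Math. 137 (1993), 531--559.

\bibitem[Del80]{Del80}
P.\,Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[DW22]{DW22}
J.\,Desjardins, R.\,Winter, \emph{Density of rational points on a family of del Pezzo surfaces of degree one}, Adv. Math. 405 (2022); arXiv:2102.05563.

\bibitem[Dol12]{Dol12}
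I.\,Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge Univ. Press, 2012.

\bibitem[DLPU20]{DLPU20}
I.\,Dolgachev, A.\,Laface, U.\,Persson, G.\,Urz\'ua, \emph{Chilean configuration of conics, lines and points}, arXiv:2008.09627.

\bibitem[FJ08]{FJ08}
M.\,Fried, M.\,Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem[Gao26]{Gao26}
R.\,Gao, \emph{Generalized Iskovskikh surfaces and unirationality of del Pezzo surfaces of degree~$2$}, arXiv:2610.39284.

\bibitem[Isk79]{Isk79}
V.\,A.\,Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979), 19--43.

\bibitem[Kol00]{Kol00}
J.\,Koll\'ar, \emph{Fundamental groups of rationally connected varieties}, Michigan Math. J. 48 (2000), 359--368.

\bibitem[Kol02]{Kol02}
J.\,Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu 1 (2002), 467--476.

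\bibitem[KM17]{KM17}
J.\,Koll\'ar, M.\,Mella, \emph{Quadratic families of elliptic curves and unirationality of degree $1$ conic bundles}, Amer. J. Math. 139 (2017), 915--936.

\bibitem[Man74]{Man74}
Yu.\,I.\,Manin, \emph{Cubic forms: algebra, geometry, arithmetic}, North-Holland, 1974.

\bibitem[Rai13]{Rai13}
E.\,Rains, \emph{Generalized Hitchin systems on rational surfaces}, arXiv:1307.4033.

\bibitem[STV14]{STV14}
C.\,Salgado, D.\,Testa, A.\,V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree $2$}, J. Lond. Math. Soc. 90 (2014), 121--139.

\bibitem[SvL14]{SvL14}
C.\,Salgado, R.\,van Luijk, \emph{Density of rational points on del Pezzo surfaces of degree one}, Adv. Math. 261 (2014), 154--199.

\bibitem[SGA7]{SGA7}
P.\,Deligne, N.\,Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[Shi90]{Shi90}
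T.\,Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990), 211--240.

\bibitem[Shr26]{Shr26}
C.\,Shramov, \emph{Unirationality of del Pezzo surfaces of degree $2$ from ramification points}, arXiv:2612.27100.

\bibitem[Tr19]{Tr19}
A.\,Trepalin, \emph{Quotients of del Pezzo surfaces}, arXiv:1906.04030.

\bibitem[Ul08]{Ul08}
M.\,Ulas, \emph{Rational points on certain del Pezzo surfaces of degree one}, Glasg. Math. J. 50 (2008), 557--564.

\bibitem[Yan92]{Yan92}
V.\,I.\,Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles over large arithmetic fields}, Ast\'erisque 209 (1992), 311--320.

\end{thebibliography}

\end{document}
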